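\documentclass{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}

\newcommand{\Flat}{\mathsf{Flat}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\hol}{\operatorname{hol}}
\newcommand{\SL}{\mathrm{SL}_2(\mathbb{R})}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}

\begin{document}
\title{Unmarked spectra determine generic flat metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an analogue of Wolpert's theorem for flat metrics coming from quadratic differentials. In every stratum of translation surfaces, and in all but finitely many strata of holomorphic quadratic differentials, almost every unit area metric is determined up to isometry by the set of lengths of its closed geodesics. Neither markings nor multiplicities are needed, and the competing unit area metric may have any genus and lie in any stratum. Within a stratum, the metrics determined in this way contain an open dense set. We also prove that almost every translation surface is determined within its stratum by its Laplace spectrum.
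\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $\Flat(S)$ be the space of unit area flat metrics coming from quadratic differentials on a surface $S$. Duchin, Leininger, and Rafi \cite{DLR} showed that the lengths of a set of simple closed curves determine such a metric exactly when the set is dense in $\mathcal{PMF}(S)$. Fu \cite{Fu} carried this over to strata of large dimension, and showed that finitely many closed curves determine a metric locally in any stratum. In these theorems, and in the later rigidity theorems \cite{BL,Lo}, each length comes labelled by its curve. Without the labels rigidity can fail, since Sunada's construction produces distinct flat metrics with the same unmarked length spectrum \cite[Section~7.3]{DLR}. For hyperbolic surfaces, Wolpert \cite{Wo} proved that such coincidences are exceptional.

In this paper we prove that they are exceptional for flat metrics too. A \emph{flat surface} is a closed surface of genus at least two with a nonzero holomorphic quadratic differential. We write $\LL(X)\subset\R$ for the set of lengths of closed geodesics of $X$, without multiplicities. A connected component of a stratum is \emph{admissible} if at least one of the following holds:
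\begin{itemize}
\item the holonomy is trivial, so that its points are translation surfaces;
\item the genus is $2$, or is at least $5$;
\item it is the principal stratum or a hyperelliptic component.
\end{itemize}
Only finitely many components, all in genus $3$ and $4$, are not admissible. In Section~\ref{flat} we define \emph{transcendental} surfaces by a condition that excludes countably many curves from each Teichm\"uller disk.

\begin{theorem}\label{main}
Let $X$ be a transcendental flat surface whose $\SL$-orbit is dense in an admissible component. If $Y$ is a flat surface of any genus, with the same area as $X$ and with $\LL(Y)=\LL(X)$, then $Y$ is isometric to $X$.
\end{theorem}

Density refers to surfaces of the same area, and isometries may reverse orientation. The hypotheses hold for almost every $X$. In particular they hold when $X$ is \emph{generic}, which amounts to algebraic independence of its periods. Combining Theorem~\ref{main} with Fu's local theorem gives an open set, as in Wolpert's result.

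\begin{cor}\label{open}
In each admissible component there is an open dense set of full measure of unit area surfaces $X$ that are determined up to isometry by $\LL(X)$ among the unit area surfaces of their stratum. For every closed surface $S$ of genus at least two, an open dense set of metrics in $\Flat(S)$ is determined in this way within all of $\Flat(S)$.
\end{cor}

The same method answers Kac's question for generic translation surfaces. The Laplacian is always the Friedrichs extension.

\begin{theorem}\label{laplace}
Let $X$ be a generic translation surface in any stratum, and let $Y$ be a translation surface with the same Laplace spectrum. If the stratum of $Y$ has dimension at most that of $X$, then $Y$ is isometric to $X$. If all zeroes of $X$ are simple, no assumption on the stratum of $Y$ is needed.
\end{theorem}

The key technical result is that an equality of length sets spreads from one transcendental point to the whole Teichm\"uller disk. It holds in every stratum and every orbit closure. Let $\Lambda(X)\subset\C$ be the set of holonomy vectors of saddle connections. We write $X\approx Y$ if every vector in either of the sets $\Lambda(X)$, $\Lambda(Y)$ is a sum of vectors in the other that all point in its direction.

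\begin{theorem}\label{key}
Let $X$ be transcendental and let $Y$ be any flat surface with $\LL(Y)=\LL(X)$. After rotating or reflecting $Y$, we have $X\approx Y$, and $\LL(AX)=\LL(AY)$ for all $A\in\SL$.
\end{theorem}

Wolpert's proof and its descendants \cite{BCK,BLS} use the analyticity of length functions on Teichm\"uller space. Flat lengths are only piecewise analytic, and $Y$ may be a very special point of a different stratum. We replace analyticity by algebra and by the $\SL$-action. From Wolpert we keep the plan of moving the pair to a place where the spectrum is easy to read. Independence of lengths has been used to remove labels for metric graphs \cite{GS} and for point configurations \cite{GGTZ}, and Section~\ref{algebra} is in that spirit. We do not treat the remaining components in genus $3$ and $4$, or the unmarked spectrum of simple curves alone.

\medskip
\noindent\textbf{Outline of paper.} Section~\ref{flat} fixes notation and relates saddle connections to closed geodesics. Section~\ref{algebra} contains two algebraic lemmas, one producing a triangle of $Y$ with the same arithmetic as $X$ and one passing this property to a neighboring triangle. Section~\ref{align} combines them to prove Theorem~\ref{key}. In Section~\ref{onecyl} we reconstruct certain one-cylinder surfaces from their saddle connection vectors. Section~\ref{rigid} moves $X$ toward such a surface and proves Theorem~\ref{main} and Corollary~\ref{open}. Theorem~\ref{laplace} is proved in Section~\ref{wave}.

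\section{Flat Surfaces and Saddle Connections}\label{flat}

We refer to \cite{DLR,Fu} for background. The cone points of a flat surface are the zeroes of the differential, and there are no marked points. Holonomy vectors are defined up to sign, and $\Lambda(X)$ contains both signs. Every essential closed curve has a geodesic representative that is a chain of saddle connections making angles at least $\pi$ on both sides. It is unique unless the curve is homotopic into a cylinder, in which case we use a boundary component. A saddle connection that is a loop is a closed geodesic. Any family of saddle connections with disjoint interiors extends to a triangulation.

Let $H$ be the rational homology of $X$ relative to its cone points if the holonomy is trivial. Otherwise let $H$ be the anti-invariant part of the corresponding group for the orientation double cover. Each saddle connection determines, up to sign, a class in $H$ whose period is its holonomy vector. The period maps $\hol_X\colon H\to\C$ are local coordinates on the stratum. In genus $g$ with $n$ zeroes, $\dim H$ is $2g+n-1$ in the first case and $2g+n-2$ in the second.

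Choose non-parallel $z_1,z_2\in\Lambda(X)$, and let $k$ be the smallest subfield of $\R$ with $\Lambda(X)\subset kz_1+kz_2$. This field is finitely generated, independent of the choice, and constant on the orbit of $X$. We call $X$ \emph{transcendental} if the real and imaginary parts of $z_2/z_1$ are algebraically independent over $k$. Since $z_2/z_1$ is a coordinate on the Teichm\"uller disk of $X$, this fails only on countably many real algebraic curves in the disk.

Extend $z_1,z_2$ to the list $z_1,\dots,z_N$ of periods of a basis of $H$. We say that $X$ has \emph{independent periods} if the real and imaginary parts of $z_2/z_1,\dots,z_N/z_1$ are algebraically independent over $\Q$. Such a surface is transcendental. Indeed, write $z_j=a_jz_1+b_jz_2$ for $j\geq3$ with $a_j,b_j$ real. These coefficients generate $k$. Together with the real and imaginary parts of $z_2/z_1$, they are $2N-2$ numbers generating a field of transcendence degree $2N-2$. Also, parallel saddle connections of such a surface have proportional classes in $H$, because $z\bar z'=\bar zz'$ must hold as a polynomial identity.

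We call $X$ \emph{generic} if it has independent periods and its orbit is dense in its component. Almost every surface is generic, by ergodicity \cite{M1,V}. In fact the first condition implies the second by \cite{EMM,Wr}, although we will not need this.

The first lemma is established in the proof of \cite[Theorem~3]{Fu}. There, twice the length of a saddle connection with distinct endpoints is written as a signed sum of the lengths of five closed geodesics.

\begin{lemma}[Fu]\label{fu}
The length of every saddle connection of a flat surface $Y$ is a rational linear combination of elements of $\LL(Y)$.
\end{lemma}

The second is a variant of \cite[Lemma~2]{Fu} that also controls the intermediate directions.

\begin{lemma}\label{closing}
Every saddle connection $s$ of a flat surface $Y$ lies on a closed geodesic that traverses $s$ once and traverses no other saddle connection parallel to $s$.
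\end{lemma}

\begin{proof}
Let $s$ run from $p$ to $q$. Let $\hat Y$ be $Y$ if the holonomy is trivial, and the orientation double cover otherwise. Choose a direction $\theta$ parallel to no saddle connection, so that the flow on $\hat Y$ in direction $\theta$ is minimal.

The directions at $q$ making an angle greater than $\pi$ with $s$ on both sides form an open arc whose ends are parallel to $s$. Its length is at least $\pi$, and at least $2\pi$ if the holonomy is trivial. It therefore contains the projection of an outgoing separatrix of the flow. Likewise, the corresponding arc at $p$ contains the projection of an incoming separatrix. Fix a short subsegment $[x,x']$ of the latter. Follow the outgoing separatrix until it comes within $\epsilon$ of $x$, go straight to $x'$, and continue to $p$. This gives a path $\eta$ from $q$ to $p$ with two corners of exterior angle $O(\epsilon)$. Its total variation transverse to $\theta$ is at most $\epsilon$.

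Let $\gamma$ be the geodesic homotopic to $\eta$ rel endpoints. Triangles in the $\mathrm{CAT}(0)$ universal cover have angle sum at most $\pi$, so the directions of $\gamma$ and $\eta$ at each end differ by $O(\epsilon)$. Geodesics minimize transverse variation, and saddle connection lengths are bounded below. Hence every saddle connection of $\gamma$ has direction within $O(\epsilon)$ of $\theta$. For small $\epsilon$, the concatenation $s\gamma$ is the required closed geodesic.
\end{proof}

\section{Square Roots and Trilateration}\label{algebra}

Let $X$ be transcendental. After multiplying $X$ by a suitable complex number, we may assume that $z_1,z_2,\bar z_1,\bar z_2$ are algebraically independent over $k$. Put
\[
L=kz_1+kz_2,\qquad \mathcal O=k[z_1,z_2,\bar z_1,\bar z_2],
\]
and let $F\subset\C$ be the fraction field of $\mathcal O$. For each direction $d$ that contains a nonzero vector of $L$, choose such a vector $z_d$. For a finite set $I$ of these directions let $e_I=\prod_{d\in I}|z_d|$. Finally let
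\[
V=\sum_d k\,|z_d|.
\]
Thus $V$ contains the lengths of all saddle connections and closed geodesics of $X$.

\begin{lemma}\label{kummer}
The numbers $e_I$ are linearly independent over $F$. If $x=\sum x_Ie_I$ with $x_I\in F$ is integral over $\mathcal O$, then all $x_I$ lie in $\mathcal O$.
\end{lemma}

\begin{proof}
The elements $z_d$ and $\bar z_d$ are pairwise non-associate primes of $\mathcal O$. Hence $e_I^2$ is squarefree, and is nonconstant when $I\neq\emptyset$. Kummer theory gives the first statement, and shows that automorphisms over $F$ change the signs of the $|z_d|$ independently. So each $x_Ie_I$ is a rational combination of conjugates of $x$, and is integral. Then $x_I^2e_I^2\in\mathcal O$, which forces $x_I\in\mathcal O$.
\end{proof}

The domain $\mathcal A=\bigoplus_I\mathcal Oe_I$ is bigraded by giving $z_j$, $\bar z_j$, and $|z_d|$ the bidegrees $(1,0)$, $(0,1)$, and $(\frac12,\frac12)$. Its part of bidegree $(1,0)$ is $L$, and its part of bidegree $(\frac12,\frac12)$ is $V$.

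\begin{lemma}\label{trilat}
Let $\alpha,\beta\in L$ be non-parallel and let $p\in\C$. If $|p|$, $|p-\alpha|$, and $|p-\beta|$ lie in $V$, then $p\in L$.
\end{lemma}

\begin{proof}
The number $u=p\bar\alpha+\bar p\alpha=|p|^2+|\alpha|^2-|p-\alpha|^2$ lies in $\mathcal A$ and has bidegree $(1,1)$. So does $u'=p\bar\beta+\bar p\beta$. We have
\begin{equation}\label{solve}
(\bar\alpha\beta-\alpha\bar\beta)\,p=u\beta-u'\alpha ,
\end{equation}
so $p=\sum p_Ie_I$ with $p_I\in F$. Now $p\bar\alpha$ is a root of $t^2-ut+|p|^2|\alpha|^2$, so it is integral over $\mathcal O$. The same holds for $p\bar\beta$. By Lemma~\ref{kummer}, $p_I\bar\alpha$ and $p_I\bar\beta$ lie in $\mathcal O$. Since $\bar\alpha$ and $\bar\beta$ are coprime, $p_I\in\mathcal O$. Thus $p\in\mathcal A$, and \eqref{solve} shows that $p$ has bidegree $(1,0)$.
\end{proof}

\begin{lemma}\label{progression}
Let $v,w\in\C$ be linearly independent over $\R$, and suppose that $|w+nv|\in V$ for all $n\in\Z$. Then some orthogonal transformation takes both $v$ and $w$ into $L$.
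\end{lemma}

\begin{proof}
The function $\phi(n)=|w+nv|^2$ is a quadratic polynomial with nonzero discriminant. By interpolation its coefficients lie in $\mathcal A$. Hilbert's irreducibility theorem \cite[Chapter~9]{Lang} gives the following fact.
\begin{itemize}
\item[$(*)$] No finitely generated field contains $|w+nv|$ for all large $n$.
\end{itemize}

Write $|w+nv|=\sum_dc_d(n)|z_d|$. For $d\ne d'$, the coefficient of $e_{\{d,d'\}}$ in $\phi(n)$ is $2c_d(n)c_{d'}(n)$. This is a polynomial in $n$, and it vanishes identically for all but finitely many pairs. Suppose that it is nonzero for some pair. Then for large $n$ at least two of the $c_d(n)$ are nonzero, so every direction that occurs belongs to one of those finitely many pairs. This contradicts $(*)$. Hence for every $n$ we have $|w+nv|=|a_nz_1+b_nz_2|$ with $a_n,b_n\in k$.

Comparing coefficients of monomials in $\phi(n)$, we see that $a_n^2$, $a_nb_n$, and $b_n^2$ are polynomials in $n$ of degree at most two. By unique factorization in $k[n]$ they equal $fa^2$, $fab$, and $fb^2$ for some polynomials $f,a,b$. If $a$ and $b$ were both constant, all the vectors $a_nz_1+b_nz_2$ would be parallel, again contradicting $(*)$. So $f$ is constant, and $a,b$ have degree at most one. Evaluating at an integer shows that $f$ is a square in $k$. Therefore $\phi(n)=|w'+nv'|^2$ for some $v',w'\in L$. The pairs $(v,w)$ and $(v',w')$ have the same Gram matrix, and the lemma follows.
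\end{proof}

\section{From Lengths to Saddle Connections}\label{align}

We keep the notation of Section~\ref{algebra}.

\begin{prop}\label{aligned}
Let $Y$ be a flat surface all of whose saddle connections have length in $V$. After rotating or reflecting $Y$, we have $\Lambda(Y)\subset L$.
\end{prop}

\begin{proof}
By \cite{M2}, $Y$ contains a cylinder. Let $v$ be the holonomy of its core, and let $w$ be that of a saddle connection crossing it. Every $w+nv$ lies in $\Lambda(Y)$, so by Lemma~\ref{progression} we may assume that $v,w\in L$.

Develop the cylinder so that the crossing saddle connection runs from $0$ to $w$. Let $p$ be the next cone point after $0$ on the same boundary line. It is joined by saddle connections to $0$, $w$, and $w+v$, so $p\in L$ by Lemma~\ref{trilat}. Call a triangle \emph{rational} if the holonomies of its sides lie in $L$. We have found a rational triangle, with vertices $0,p,w$, and it is a face of some triangulation.

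A flip exchanges the two diagonals of a strictly convex quadrilateral, whose six vertex distances are all lengths of saddle connections. By Lemma~\ref{trilat}, if one of the four triangles involved is rational then all four are. So a flip does not change the union $U$ of the rational faces. Any two triangulations of $Y$ by saddle connections are connected by flips \cite{T}. Hence the nonempty set $U$ is the same for all triangulations.

If $U\neq Y$, then the frontier of $U$ contains a saddle connection $e$, which must be an edge of every triangulation. But saddle connections leave each cone point in a dense set of directions \cite[Lemma~2]{Fu}. So some saddle connection leaves the opposite vertex of a face adjacent to $e$ and crosses $e$. It extends to a triangulation without $e$, a contradiction. Thus every face of every triangulation is rational.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{key}]
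Multiply $X$ and $Y$ by the same complex number so that Section~\ref{algebra} applies. By Lemma~\ref{fu}, every saddle connection of $Y$ has length in $V$. By Proposition~\ref{aligned} we may assume that $\Lambda(Y)\subset L$.

For a closed geodesic $\gamma$ on either surface, let $m_d(\gamma)\in k|z_d|$ be the total length that $\gamma$ travels parallel to $d$. The length of $\gamma$ is $\sum_dm_d(\gamma)$. By Lemma~\ref{kummer}, this one real number determines every $m_d(\gamma)$. So the two surfaces realize the same collection of tuples $(m_d)_d$.

A matrix $A\in\SL$ takes geodesics to geodesics, and it multiplies $m_d$ by $|Az_d|/|z_d|$. This gives $\LL(AX)=\LL(AY)$. By Lemma~\ref{closing}, the length of a saddle connection in direction $d$ on either surface equals $m_d(\gamma)$ for some $\gamma$ on that surface. It is therefore a sum of lengths of saddle connections in direction $d$ on the other surface. This gives $X\approx Y$.
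\end{proof}

\section{One-Cylinder Surfaces}\label{onecyl}

Suppose that a flat surface is a union of horizontal cylinders. We call its horizontal saddle connections \emph{edges}. Develop one cylinder to the strip $\R\times[0,h]$. Let $P\subset\R$ be the set of abscissas of the cone points on the top line. Let $R\subset\R$ be the set of negatives of the abscissas of the cone points on the bottom line. We call $P$ and $R$ the \emph{chains} of the cylinder. They are well defined up to interchanging them, and up to replacing $(P,R)$ by $(P+x,R-x)$. The saddle connections crossing the cylinder once have the holonomies $x+ih$ with $x\in P+R$. Reading the gaps of a chain in increasing order, over one circumference, gives a cyclic word whose letters are edges.

If there is only one cylinder, then each letter occurs twice in the two words together. Let $T$ be the set of letters occurring twice in the word of $P$. Let $B$ be the set of those occurring twice in the word of $R$, and let $M$ be the set of those occurring once in each. We use the same symbol for an edge and its length. The lengths satisfy
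\begin{equation}\label{relation}
\sigma:=\sum_{a\in T}a=\sum_{b\in B}b ,
\end{equation}
and the circumference is $c=2\sigma+\sum_{m\in M}m$.

Conversely, such a pair of words and positive lengths satisfying \eqref{relation} determine a surface once a height and a twist are chosen. Its cone points correspond to the cycles of the permutation of positions in the words that jumps to the other occurrence of a letter and then steps forward. A cycle of length $j$ gives the cone angle $j\pi$. The holonomy is trivial exactly when $T$ and $B$ are empty.

We call a one-cylinder flat surface a \emph{model} if $h>c$, all rational linear relations among the edge lengths are multiples of \eqref{relation}, and the words are of one of the following types.
\begin{enumerate}
\item[(I)] $T=B=\emptyset$.
\item[(II)] After the letters of $M$ are deleted, neither word is of the form $ww$. In particular $|T|,|B|\geq2$. Moreover $(|T|,|B|)\neq(2,2)$.
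\item[(III)] The words are $(a_1\cdots a_r)^2$ and $(b_1\cdots b_s)^2$ with $r,s\geq2$.
\end{enumerate}
A model of genus $g$ with $n$ zeroes has $2g-2+n$ edges. Counting dimensions shows that its period map is injective on $H$.

\begin{prop}\label{exist}
Every admissible component contains a model of any given area.
\end{prop}

\begin{proof}
Varying the lengths and the height does not change the component, so it is enough to find suitable words. Every component with trivial holonomy contains a one-cylinder surface \cite{Z}, and this gives type (I).

For nontrivial holonomy we use Lanneau's classification \cite{La}. The hyperelliptic components without poles consist of double covers of spheres in $\mathcal Q(r-2,s-2,-1^{r+s})$ with $r,s\geq2$. They are branched over the poles and over those of the two remaining points that have even order. Every component in genus $2$ without poles is of this kind. In genus at least $5$, each stratum has exactly one non-hyperelliptic component. The words of type (III) give precisely these double covers, the involution being the translation of the cylinder by $c/2$.

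It remains to use type (II). A zero of order $j+j'$ can be split into zeroes of orders $j$ and $j'$ joined by a new edge. This inserts a new letter at two places in the words. It preserves type (II), because deleting a letter from a word $ww$ leaves a word of that form. Now put
\[
u_j=\prod_{i=1}^ja_ia_i'a_ia_i',\qquad v_j=\prod_{i=1}^jb_ib_i'b_ib_i'.
\]
For $g\geq5$, the pair $(u_2m,\ v_{g-3}m)$ has type (II) and lies in $\mathcal Q(4g-4)$. Splitting the zero reaches every stratum of genus $g$. The pair $(u_2,v_2)$ has type (II) and lies in $\mathcal Q(6,6)$. The pair
\[
(a_1m_1a_1\,a_2m_2a_2\,a_3m_3a_3,\quad b_1m_1b_1\,m_2\,b_2m_3b_2)
\]
has type (II) and lies in $\mathcal Q(3,2,2,1)$. Splitting the zeroes of these two reaches the principal strata in genus $4$ and $3$, which are connected.

Finally, a model of type (II) does not lie in a hyperelliptic component. An involution would preserve every edge, since the lengths are distinct. It would then preserve the top of the cylinder, and would be the translation by $c/2$. This would make the word of $P$ a square.
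\end{proof}

\begin{prop}\label{decode}
Let $X$ be a model, and let $Y$ be a flat surface of the same area with $X\approx Y$. If $X$ has type \textup{(III)}, assume also that $\LL(X)=\LL(Y)$. Then $Y$ is isomorphic to $X$.
\end{prop}

\begin{proof}
Let $P,R$ be the chains of $X$, put $D=P+R$, and let $\Gamma\subset\R$ be the group generated by the edge lengths. No edge length of $X$ is a sum of edge lengths in a nontrivial way. This is clear in type (I), and it follows from $|T|,|B|\geq2$ in the other types. In particular the edge lengths are distinct.

Every vector in $\Lambda(Y)$ has imaginary part in $h\Z$. So the height modulo $h$ and sign is a well-defined function on $Y$, and all horizontal leaves are compact. Thus $Y$ is a union of horizontal cylinders with heights in $h\Z$.

Each edge length of $X$ is a sum of edge lengths of $Y$, and each of these is a sum of edge lengths of $X$. Hence every edge length of $X$ occurs in $Y$. On either surface, the total length of the edges is the sum of the circumferences. So the circumferences of $Y$ add up to at least $c$. Since $Y$ has area $ch$, all its cylinders have height $h$, and its edges have exactly the same lengths as those of $X$. We give them the same names.

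A vector with imaginary part $h$ is not a sum of two or more vectors of $\Lambda(X)$ or $\Lambda(Y)$ pointing in its direction. So $D$ is the union of the sets $P'+R'$ over the cylinders of $Y$. As $D$ is a finite union of cosets of $c\Z$, every period of $D$ or of one of the sets $P'+R'$ lies in $\Gamma\cap\Q c$. This group is $c\Z$ if $M\neq\emptyset$, and is $\sigma\Z$ if $M=\emptyset$. Hence $Y$ has one cylinder, unless $M=\emptyset$ and $Y$ has two cylinders of circumference $\sigma$.

The distinct edge lengths determine the gluing. It therefore suffices to prove that $Y$ has one cylinder, and that its chains can be normalized so that $(P',R')=(P,R)$.

We will use support functions. For a set $Z$ contained in a coset of $\Gamma$ and a homomorphism $y\colon\Gamma\to\R$, let $f_Z(y)=\max_{z\in Z}y(z-z_0)$ whenever this is finite. Changing the base point $z_0\in Z$ adds a linear function. With compatible base points, $f_{Z+Z'}=f_Z+f_{Z'}$.

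\medskip
\noindent\textit{Case 1}: type (I).

Here $\Gamma=\Z^M$, $|M|\geq3$, and $Y$ has one cylinder. Each of the words of $P,R,P',R'$ contains every letter once, so up to translation each chain is a cyclic order on $M$. The function $f_P+f_R-f_{P'}-f_{R'}$ is linear on $E=\{y\in\R^M:\sum y_a=0\}$.

For a proper nonempty $U\subset M$, let $E_U\subset E$ be the hyperplane $\sum_{a\in U}y_a=0$. The function $f_P$ is the support function of a simplex whose edges correspond to the ways of cutting the cyclic order into two intervals. If $U$ is not an interval of $P$, then $f_P$ has no crease along $E_U$, and we set $W_U(P)=\emptyset$. Otherwise write the word as $u_1\cdots u_rv_1\cdots v_s$ with $U=\{u_1,\dots,u_r\}$. Then the crease of $f_P$ along $E_U$ is the cone
\[
W_U(P)=\Big\{y\in E_U:\ \sum_{i\le j}y_{u_i}<0\text{ for }0<j<r,\quad\sum_{i\le j}y_{v_i}<0\text{ for }0<j<s\Big\},
\]
and across it the gradient jumps by the indicator vector of $U$. Comparing jumps gives
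\begin{equation}\label{jump}
\mathbf 1_{W_U(P)}+\mathbf 1_{W_U(R)}=\mathbf 1_{W_U(P')}+\mathbf 1_{W_U(R')}
\end{equation}
almost everywhere on $E_U$. For fixed $U$, the nonempty cones differ by permutations of coordinates, so they have equal solid angles. Each of them determines its cyclic order, through its facets. In particular, $U$ is an interval of as many of $P,R$ as of $P',R'$.

Suppose that some $U$ is an interval of exactly one of $P,R$, say $P$. By \eqref{jump}, one of $P',R'$ is a translate of $P$, say $P'$. Then $f_{R'}-f_R$ is linear, so $R'$ is a translate of $R$.

If there is no such $U$, then all four cyclic orders have the same intervals. Each is then the order of $P$ or its reverse. The reverse has the cone $-W_U(P)$, which is disjoint from $W_U(P)$, so \eqref{jump} shows that it occurs equally often on both sides.

In either situation we may normalize so that $P'=P$ and $R'=R+x$. Then $D+x=D$, so $x\in c\Z$ and $R'=R$.

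\medskip
\noindent\textit{Case 2}: type (II).

Let $\Gamma_M,\Gamma_T,\Gamma_B$ be generated by $M$, by $T\cup M$, and by $B\cup M$. Then $\Gamma_T\cap\Gamma_B=\Gamma_M+\sigma\Z$. Bars will denote images modulo $\Gamma_M$. The sets $\bar P$ and $\bar R$ are invariant under $2\sigma$, and by hypothesis neither is invariant under $\sigma$. We call the fibers of $P\to\bar P$ and $R\to\bar R$ \emph{blocks}. They are the maximal runs of points whose gaps lie in $M$.

Choose a block $R_0$ with $\bar R_0+\sigma\notin\bar R$. Then $P+R_0$ is the intersection of $D$ with a coset of $\Gamma_T$. Its image is a translate of $\bar P$, so $D$ is not invariant under $\sigma$. Consequently the periods of $D$ are $c\Z$, and $Y$ has one cylinder.

The word of $P'$ has total length $c$. So it contains each letter of $M$ once, each letter of $T$ exactly $2-j$ times, and each letter of $B$ exactly $j$ times, for some $j\in\{0,1,2\}$.

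Suppose that $j=1$, and project to
\[
\Gamma/(\Gamma_M+\sigma\Z)=\Z^T/\Z(1,\dots,1)\ \oplus\ \Z^B/\Z(1,\dots,1).
\]
The image of $D$ is a product set. Hence $f_D(y_1+y_2)=f_D(y_1)+f_D(y_2)$ for functionals $y_1,y_2$ on the two summands. Both $f_{P'}$ and $f_{R'}$ are subadditive, so each satisfies the same identity. The convex hull of the image of $P'$ is therefore the product of its two projections. These are simplices with $|T|$ and $|B|$ vertices, while the image of $P'$ has at most $|T|+|B|$ points. Thus $|T||B|\leq|T|+|B|$, which type (II) excludes. After interchanging $P'$ and $R'$ if necessary, we have $j=0$.

Now $P'$ lies in one coset of $\Gamma_T$. So $P+R_0=P'+R''$, where $R''$ is the part of $R'$ in some coset of $\Gamma_T$. The image of $R''$ is a coset of $2\sigma\Z$ or of $\sigma\Z$, and the latter would make $\bar P$ invariant under $\sigma$. Hence $P+R_0=P'+R_0'$ for a single block $R_0'$ of $R'$.

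Normalize so that $\min R_0'=\min R_0$. Then $\bar P'=\bar P$, and corresponding blocks satisfy
\[
P_i+R_0=P_i'+R_0'.
\]
So $\min P_i=\min P_i'$ for every $i$. Taking differences of consecutive minima shows that $P_i$ and $P_i'$ involve the same letters of $M$. Using minima as base points, we have
\[
f_{P_i}-f_{P_i'}=f_{R_0'}-f_{R_0}.
\]
The left side depends only on the values of $y$ on the letters of $P_i$, and the right side does not depend on $i$. Two consecutive blocks have no letter in common, so both sides vanish. Each block is the vertex set of a simplex, so $P_i'=P_i$ for all $i$, and $P'=P$.

The symmetric argument shows that $R'$ is a translate of $R$. The translation preserves $D$, so $R'=R$.

\medskip
\noindent\textit{Case 3}: type (III).

Let $\pi$ be the projection of $\Gamma/\sigma\Z$ to its summand $\Z^T/\Z(1,\dots,1)$. Up to translation, $\pi(D)$ is the vertex set of a simplex, and the steps $\pi(a_1),\dots,\pi(a_r)$ run around a cycle through all its vertices. Distinct ordered pairs of distinct vertices have distinct differences.

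Let $P',R'$ be the chains of a cylinder of $Y$. The word of $P'$ has length in $\sigma\Z$, so if it contains one letter of $T$ then it contains all of them. Suppose that it does. Since $\pi(P')$ lies in a translate of $\pi(D)$, these letters occur in the cyclic order $a_1,\dots,a_r$, and $\pi(P')$ is the whole translate. Then $\pi(R')$ is a point, so the word of $R'$ has no letter of $T$.

The same reasoning applies to $B$, and with $P'$ and $R'$ interchanged. So we may normalize so that $P'=P$ and $R'=R+x$. Then $D+x\subset D$, which forces $x\in\sigma\Z$ and $R'=R$. If $Y$ has one cylinder, we are done.

Otherwise $Y$ has two cylinders, each with the words $a_1\cdots a_r$ and $b_1\cdots b_s$. Following the cycles of positions shows that $a_1$ is a loop in $X$ exactly when $r$ is even, and is a loop in $Y$ exactly when $r$ is odd. On either surface, a closed geodesic of length $a_1<h$ must be horizontal, and so must be the loop $a_1$. Hence the number $a_1$ lies in exactly one of $\LL(X)$ and $\LL(Y)$, a contradiction.
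\end{proof}

\section{Unmarked Length Spectral Rigidity}\label{rigid}

We now pass from models to surfaces with dense orbit. The next proposition involves no transcendence. It shows, for example, that a translation surface with dense orbit is determined by its area and its set of saddle connection vectors.

\begin{prop}\label{transport}
Let $X$ have dense orbit in an admissible component, and let $Y$ be a flat surface of the same area with $X\approx Y$. If the component is hyperelliptic with nontrivial holonomy, assume also that $\LL(AX)=\LL(AY)$ for all $A\in\SL$. Then $Y$ is isomorphic to $X$.
\end{prop}

\begin{proof}
Let $X_\infty$ be a model in the component, with the area of $X$. Choose $A_n\in\SL$ so that $X_n=A_nX$ converges to $X_\infty$, and put $Y_n=A_nY$. Then $X_n\approx Y_n$, so the shortest saddle connections of $X_n$ and $Y_n$ have the same length. This length is bounded below. After passing to a subsequence, $Y_n$ therefore converges within its stratum to a surface $Y_\infty$.

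A saddle connection of $X_\infty$ persists in $X_n$ for large $n$. There its holonomy is a sum of boundedly many parallel vectors in $\Lambda(Y_n)$. Along a subsequence, each of these converges to the holonomy of a straight chain of saddle connections of $Y_\infty$. The same holds with the roles exchanged, so $X_\infty\approx Y_\infty$. Convergence in a stratum is bi-Lipschitz with constants tending to $1$, so the equality $\LL(X_n)=\LL(Y_n)$, when it is assumed, also passes to the limit. By Proposition~\ref{decode}, $Y_\infty$ is isomorphic to $X_\infty$.

For large $n$, we may now regard $X_n$ and $Y_n$ as points of one period chart about $X_\infty$. Let $e\in H$ be the class of an edge of a triangulation of $X_\infty$. The vector $\hol_{Y_n}(e)$ is a sum of holonomies of boundedly many saddle connections of $X_n$ of bounded length. Their classes lie in a finite subset of $H$. So along a subsequence,
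\[
\hol_{Y_n}(e)=\hol_{X_n}(e')
\]
for a fixed $e'\in H$. In the limit, $\hol_{X_\infty}(e)=\hol_{X_\infty}(e')$. The period map of a model is injective, so $e'=e$. The edges of the triangulation span $H$, so $Y_n=X_n$ for some $n$. Applying $A_n^{-1}$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Theorem~\ref{key}, a rotation or reflection of $Y$ satisfies all the hypotheses of Proposition~\ref{transport}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{open}]
Generic surfaces have full measure, so it suffices to show that the conclusion holds near each generic $X$. Suppose that $X_n\to X$, and that $Y_n$ is a unit area surface in the same stratum with $\LL(Y_n)=\LL(X_n)$. We show that $Y_n$ is isometric to $X_n$ along a subsequence.

Essential curves on $Y_n$ have length bounded below. By Mumford's criterion, after changing markings and passing to a subsequence, $Y_n$ converges to some $Y\in\Flat(S)$. Under convergence in $\Flat(S)$, length ratios tend to $1$ uniformly over all curves; this follows from \cite[Theorem~4]{DLR} and the compactness of the space of projective currents. Hence $\LL(Y)=\LL(X)$, and $Y$ is isometric to $X$ by Theorem~\ref{main}. Changing markings again, and possibly orientations, we may assume that $Y_n\to X$ in the stratum.

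By \cite[Theorem~3]{Fu}, there is a finite set $\Sigma$ of closed curves whose marked lengths are injective on a neighborhood of $X$ in its stratum of flat metrics. Fix $\gamma\in\Sigma$. Along a subsequence, $\ell(\gamma,Y_n)=\ell(\gamma',X_n)$ for a fixed curve $\gamma'$. In the limit, $\ell(\gamma,X)=\ell(\gamma',X)$.

Parallel saddle connections of $X$ have proportional classes, so they remain parallel nearby, with constant length ratios. In particular the geodesic chains representing $\gamma$ and $\gamma'$ remain geodesic near $X$. By Lemma~\ref{kummer}, they travel the same distance in each direction on $X$. So $\gamma$ and $\gamma'$ have equal lengths throughout a neighborhood of $X$. Therefore $\ell(\gamma,Y_n)=\ell(\gamma,X_n)$ for all $\gamma\in\Sigma$ and large $n$ in a subsequence, and $Y_n$ is isometric to $X_n$.

The principal stratum is open and dense in $\Flat(S)$. When $X$ lies in it, the same argument therefore applies to arbitrary $Y_n\in\Flat(S)$.
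\end{proof}

\section{The Laplace Spectrum}\label{wave}

The spectrum determines the heat trace, which satisfies \cite{C}
\begin{equation}\label{heat}
\operatorname{Tr}e^{-t\Delta}=\frac{\operatorname{Area}}{4\pi t}+\frac1{12}\sum_j\Big(\frac{2\pi}{\Theta_j}-\frac{\Theta_j}{2\pi}\Big)+o(1),\qquad t\to0,
\end{equation}
where the $\Theta_j$ are the cone angles. It also determines the wave trace $\operatorname{Tr}e^{it\sqrt\Delta}$. By a \emph{closed orbit} we mean either a closed geodesic missing the cone points, or a closed chain of saddle connections with no condition on the angles. The lengths of closed orbits form a discrete set. For $\rho$ a cutoff function equal to $1$ near $t_0>0$ and with small support, let
\[
I(\xi)=e^{i\xi t_0}\int\rho(t)e^{-i\xi t}\operatorname{Tr}e^{it\sqrt\Delta}\,dt .
\]
We use the following results of Hillairet \cite{H}; see also \cite{Wu,FW,FHH}.
\begin{enumerate}
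\item[(W1)] Every positive singular time of the wave trace is the length of a closed orbit. As $\xi\to+\infty$, $I(\xi)$ is the sum of the contributions of the oriented closed orbits of length $t_0$.
\item[(W2)] Suppose that each boundary component of a cylinder of circumference $t_0$ is a single saddle connection. The cylinder, together with its boundary, contributes $(C+o(1))\,\mathfrak a\,t_0^{-1/2}\xi^{1/2}$, where $\mathfrak a$ is its area.
\item[(W3)] Consider a chain of $n$ saddle connections of lengths $l_j$, with primitive length $t_1$. Suppose that it makes angles $\eta_j\not\equiv\pm\pi\pmod{\Theta_j}$ at cone points of angles $\Theta_j$. It contributes
\[
(C_n+o(1))\,t_1\,\xi^{-n/2}\prod_j l_j^{-1/2}S_{\Theta_j}(\eta_j),
\]
where
\[
S_\Theta(\eta)=\frac{-\sin(2\pi^2/\Theta)}{2\Theta\sin\frac{\pi(\pi+\eta)}\Theta\,\sin\frac{\pi(\pi-\eta)}\Theta}.
\]
\end{enumerate}
Here $C$ and $C_n$ are nonzero universal constants, and $\eta=0$ means backtracking. For $\Theta\geq4\pi$ we have $S_\Theta(0)<0$, and $S_\Theta(\eta)>0$ when $\pi<\eta<\Theta-\pi$. We say that $t_0$ has \emph{order} $a$ if $\xi^{-a}I(\xi)$ has a finite nonzero limit.

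\begin{lemma}\label{hear}
Let $X$ be a translation surface with independent periods, and let $s$ be a saddle connection of length $l$. All saddle connections parallel to $s$ have length $l$. If $s$ is a loop, then the least positive singular time in $\Q l$ is $l$, and it has order $\pm\frac12$. Otherwise it is $2l$, and it has order $-1$.
\end{lemma}

\begin{proof}
A saddle connection does not separate $X$, since its holonomy is nonzero. So some closed curve missing the cone points crosses it once, and its class in integral relative homology is primitive. Parallel saddle connections have proportional classes, so when oriented alike they are homologous. They therefore all have length $l$. Either all are loops, or all run from a point $p$ to a point $q\neq p$.

Two distinct homologous saddle connections cut $X$ into two pieces, each lying to the left of one and to the right of the other. So they cannot lie on the same boundary component of a cylinder. Thus every cylinder parallel to $s$ is as in (W2) and has circumference $l$. By Lemma~\ref{kummer}, a closed orbit with length in $\Q l$ is everywhere parallel to $s$.

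Suppose that the saddle connections are loops. The shortest such orbits have length $l$. A loop makes odd multiples of $\pi$ as angles on its two sides, and an angle $\pi$ means that it bounds a cylinder. If there are cylinders, their contributions add up to a nonzero term of order $\frac12$, and the remaining loops contribute $O(\xi^{-1/2})$. If there are none, every loop has $\pi<\eta<\Theta-\pi$. The contributions then have the same sign, and add up to a term of order $-\frac12$.

Suppose that they are not loops. The shortest such orbits have length $2l$, and go from $p$ to $q$ along one saddle connection and back along one. If the same saddle connection is used twice, both angles are $0$. Otherwise both angles are multiples of $2\pi$ lying strictly between $\pi$ and $\Theta-\pi$. In each case the product of the two factors $S_\Theta(\eta)$ is positive. So the contributions add up to a term of order $-1$.
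\end{proof}

\begin{proof}[Proof of Theorem~\ref{laplace}]
Let $N$ and $N'$ be the complex dimensions of the strata of $X$ and $Y$. A translation surface with cone angles $2\pi m_j$ lies in a stratum of dimension $1+\sum m_j$. By \eqref{heat}, $X$ and $Y$ have the same area and the same value of $\sum(m_j-1/m_j)$. For $m\geq2$ we have $m\leq\frac43(m-1/m)$, with equality when $m=2$. Hence $N'\leq N$ automatically if the zeroes of $X$ are simple. From now on we assume that $N'\leq N$.

Let $K_X$ be the field generated by the lengths of the saddle connections of $X$. The edge lengths of a triangulation determine the periods algebraically, up to rotation. So $K_X$ has the same algebraic closure as the field generated by $|z_1|$ and the real and imaginary parts of $z_2/z_1,\dots,z_N/z_1$. The corresponding statement holds for $K_Y$. Rescale both surfaces by one factor so that $K_X$ has transcendence degree $2N-1$. Lemma~\ref{hear} for $X$ and (W1) for $Y$ give $K_X\subset K_Y$. Since $K_Y$ has transcendence degree at most $2N'-1\leq2N-1$, equality holds, and $Y$ also has independent periods.

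Now normalize $X$ as in Section~\ref{algebra}, and rescale $Y$ accordingly. By Lemma~\ref{hear} for $Y$ and (W1) for $X$, every saddle connection of $Y$ has length in $V$. By Proposition~\ref{aligned}, we may assume that $\Lambda(Y)\subset L$.

Suppose that one of the surfaces has a saddle connection of length $l$ in direction $d$. Then $l$ or $2l$ is a singular time, and so is the length of a closed orbit on the other surface. By Lemma~\ref{kummer}, that orbit is parallel to $d$. So the other surface has a saddle connection in direction $d$, of some length $l'\in\Q l$. By Lemma~\ref{hear}, the least positive singular time in $\Q l$ and its order determine both $l$ and $l'$, so $l'=l$. Hence $\Lambda(X)=\Lambda(Y)$, and Proposition~\ref{transport} shows that $Y$ is isometric to $X$.
\end{proof}

\end{document}
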